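\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\e}{\varepsilon}
\newcommand{\me}{\mathbf{e}_1}
\newcommand{\T}{\mathrm{T}}
\newcommand{\B}{\mathrm{B}}
\newcommand{\F}{\mathrm{F}}
\newcommand{\g}{\mathrm{g}}
\newcommand{\kA}{\mathcal{A}}
\newcommand{\kE}{\mathcal{E}}
\newcommand{\kF}{\mathcal{F}}
\newcommand{\kG}{\mathcal{G}}
\newcommand{\kH}{\mathcal{H}}
\newcommand{\kK}{\mathcal{K}}
\newcommand{\kR}{\mathcal{R}}
\newcommand{\kT}{\mathcal{T}}
\newcommand{\kV}{\mathcal{V}}
\newcommand{\br}{\mathsf{b}}
\newcommand{\ttau}{\widetilde{\tau}}
\newcommand{\step}[1]{\medskip\noindent\underline{Step #1}\ }

\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{thm}[lem]{Theorem}
\newtheorem{cor}[lem]{Corollary}
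\newtheorem{Def}[lem]{Definition}
\numberwithin{equation}{section}

\title[Uniqueness and coalescence of geodesics for Euclidean FPP]{Uniqueness and coalescence of semi-infinite geodesics for Euclidean first-passage percolation in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the Euclidean first-passage percolation of Howard and Newman, in any dimension $d\geq 2$ and with any exponent $\alpha>1$. We prove that, for a fixed direction, almost surely exactly one semi-infinite geodesic with that direction starts from each point, and that any two of these geodesics coalesce. Hence Busemann functions exist as almost sure limits, and the geodesics form a one-ended spanning tree. This answers a question of Howard and Newman, who proved the case $d=2$, $\alpha\geq 2$. In place of planarity we use a polynomial lower bound for the fluctuations. It provides scales at which one unusually fast path captures all geodesics with the given direction.
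\end{abstract}

\maketitle

\section{Introduction}

First-passage percolation (FPP), which goes back to Hammersley and Welsh, studies random metrics built from independent local costs. Its two main themes are the size of the fluctuations of distances and the large-scale geometry of geodesics; we refer to \cite{ADH} for a survey. In this paper a lower bound for the former is used to answer a question about the latter.

We work with the Euclidean model of \cite{HN97}. Fix $d\geq2$ and $\alpha>1$, and let $\Xi\subset\R^d$ be a Poisson point process of unit intensity. A path is a sequence $\gamma=(q_0,\dots,q_k)$ of points of $\Xi$, and its passage time is
\[
\T(\gamma)=\sum_{i=1}^k|q_i-q_{i-1}|^\alpha .
\]
Let $D(x)$ be the point of $\Xi$ nearest to $x\in\R^d$, and let $\T(x,y)$ be the infimum of $\T(\gamma)$ over paths from $D(x)$ to $D(y)$. Almost surely, for all $x,y$, it is attained by a unique self-avoiding path $\Gamma(x,y)$, called the geodesic. The law of $\Xi$ is invariant under rigid motions. By the subadditive ergodic theorem and \cite{HN97}, there is therefore a single constant $\g\in(0,\infty)$ such that $\T(0,tx)/t\to\g|x|$ as $t\to\infty$, almost surely and in mean, for every $x$.

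An infinite self-avoiding path is a geodesic if all its finite segments are. A semi-infinite geodesic $(q_i)_{i\geq0}$ with $q_i/|q_i|\to\hat x$ is called an \emph{$\hat x$-geodesic}. Two semi-infinite paths \emph{coalesce} if they differ only in finite initial segments. Howard and Newman \cite{HN01} showed that almost surely every semi-infinite geodesic has a direction, and that every direction occurs from every point. They asked whether, for a deterministic $\hat x$, there can be two $\hat x$-geodesics from one point, or two $\hat x$-geodesics that do not coalesce \cite[Question~4]{HN01}.

\subsection{Main results}
The answer is negative in all cases.

\begin{thm}\label{thm-main}
Let $d\geq2$ and $\alpha>1$, and let $\hat x$ be a deterministic unit vector. Almost surely, exactly one $\hat x$-geodesic starts from each point of $\Xi$, and any two $\hat x$-geodesics coalesce.
\end{thm}

\begin{cor}\label{cor-main}
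In the same setting, the following hold almost surely.
\begin{enumerate}
\item[(i)] For all $x,y\in\R^d$, as $|z|\to\infty$ with $z/|z|\to\hat x$, the path $\Gamma(x,z)$ converges to the $\hat x$-geodesic from $D(x)$, and the Busemann limit $\lim\,(\T(x,z)-\T(y,z))$ exists.
\item[(ii)] No doubly infinite geodesic has an end with direction $\hat x$.
\item[(iii)] The union of all $\hat x$-geodesics is a spanning tree of $\Xi$ with one end.
\end{enumerate}
\end{cor}

The direction has to be fixed in advance, since the directions with two geodesics from a given point are almost surely dense \cite[Theorem~1.10]{HN01}. By Theorem~\ref{thm-main} and Fubini's theorem they form a Lebesgue-null set.

Our starting point is Nakajima's theorem \cite{N21} that $\E\T(0,x)-\g|x|$, and hence $\E|\T(0,x)-\g|x||$, diverges in every dimension. The bound in \cite{N21} is at most logarithmic. Our argument needs a power, so we prove the following as a tool.

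\begin{prop}\label{prop-power}
There exists $\kappa>0$ such that $\E\big|\T(0,x)-\g|x|\big|\geq|x|^\kappa$ whenever $|x|$ is large.
\end{prop}

The exponent $\kappa$ that we obtain is very small, and Theorem~\ref{thm-main} comes with no rate of coalescence.

\subsection{Related works}
For $d=2$ and $\alpha\geq2$, Theorem~\ref{thm-main} and Corollary~\ref{cor-main} are due to Howard and Newman \cite{HN97,HN01}, following Newman \cite{New95} and Licea and Newman \cite{LN96}. In that range two geodesics cannot cross without sharing a vertex. This property is not available when $d=2$ and $\alpha<2$, or when $d\geq3$. The lattice coalescence theorems of \cite{DH14,AH,DEP} also rest on planarity.

In general dimension, Brito, Damron and Hanson \cite{BDH} showed that geodesic graphs on $\Z^d$ contain no doubly infinite directed path, and left their connectedness open. Alexander \cite{Ale} assumed curvature of the limit shape and a well-defined positive fluctuation exponent. He deduced that geodesics with a common direction gather in sparse bundles, but not that they are unique or coalesce. It has even been suggested that coalescence fails for large $d$; see the discussion in \cite[Section~2.5]{Ahl}.

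Polynomial lower bounds for fluctuations in the plane go back to Newman and Piza \cite{NP95}. For planar rotationally invariant models, Basu, Sidoravicius and Sly \cite{BSS23} proved that the random and non-random fluctuations have the same order, and pointed out that polynomial growth of the variance was unknown for $d\geq3$. For upper bounds see \cite{BSS26,AB}.

Several of our ingredients have precedents. Working at scales where the fluctuations attain a record is in the spirit of \cite{BSS23,Ale}. The control of directions across scales follows \cite{New95,HN01}. Rarity of disjoint geodesics is central in \cite{BHS,Ale}. In Section~\ref{sec-power}, the telescoping of expected minima is the device of Dekking and Host \cite{DH91}, and the recovery of a local change from an average over many scales resembles the rigidity argument of Ghosh and Peres \cite{GP}. The local modification in the Appendix is of the type introduced in \cite{BK93} and used in \cite{N21}.

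\subsection{Notation and terminology}
\begin{itemize}
\item $\B(x,r)$ is the closed Euclidean ball and $\B(r)=\B(0,r)$. We write $x_\parallel=x\cdot\me$ and $x_\perp=x-x_\parallel\me$, where $\me$ is the first coordinate vector. The $L^p(\P)$ norm is $\|\cdot\|_p$. Positive constants $c,C$ may change from line to line.

\item Since $\T(x,y)$ is not monotone in $\Xi$, we mostly use
\[
\tau(x,y)=\inf_{q,q'\in\Xi}\big\{2^{\alpha-1}|x-q|^\alpha+\T(q,q')+2^{\alpha-1}|q'-y|^\alpha\big\}.
\]
This decreases when points are added. It satisfies the triangle inequality because $(a+b)^\alpha\leq2^{\alpha-1}(a^\alpha+b^\alpha)$. It equals $\T(x,y)$ for $x,y\in\Xi$, and in general differs from it by at most $2^{\alpha-1}(|x-D(x)|^\alpha+|y-D(y)|^\alpha)$.

\item We put $\F(x,y)=\tau(x,y)-\g|x-y|$ and $\ttau(x,y)=\tau(x,y)-\g(y-x)_\parallel$. The function $\ttau$ also satisfies the triangle inequality. Subadditivity gives $\E\F(x,y)\geq0$.

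\item Suppose that an event states that $\Xi$ contains a finite set with a given property. Such a set is a \emph{witness} of the event. The BK inequality \cite{vdB} says that the probability that several such events have disjoint witnesses is at most the product of their probabilities. We also use the FKG inequality and the Mecke formula \cite[Theorems~20.4 and~4.4]{LP}.

\item We use the following results of \cite[Sections~1 and~2]{HN01}.
\begin{itemize}
\item[(HN1)] For some $c>0$ and all large $r$, $\P(|\T(0,r\me)-\g r|\geq r^{0.55})\leq\exp(-r^c)$.
\item[(HN2)] Almost surely, for each $q\in\Xi$ the geodesics from $q$ form a locally finite tree, and there is $C(q)<\infty$ such that every vertex $x\neq q$ of every $\Gamma(q,y)$, $y\in\Xi$, satisfies
\[
\Big|\frac{x-q}{|x-q|}-\frac{y-q}{|y-q|}\Big|\leq C(q)|x-q|^{-1/5}.
\]
\item[(HN3)] Almost surely, for each $q\in\Xi$ and each $\hat x$ there is an $\hat x$-geodesic from $q$, and the two ends of any doubly infinite geodesic have opposite directions.
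\end{itemize}
\end{itemize}

\section{Proof of the main theorem}

In this section we assume Proposition~\ref{prop-power}, which is proved independently in Section~\ref{sec-power}. By rotational invariance we take $\hat x=\me$.

The idea is as follows. Suppose that a long thin tube at the origin contains a path which is faster than usual by many times the typical fluctuation. Every $\me$-geodesic starting near the origin could use this path, so it must be almost as fast itself. Two disjoint $\me$-geodesics would then give two disjoint witnesses of a rare event, which is much less likely than one witness. All errors must be of the order of the fluctuations, with no logarithmic loss, and this is where polynomial growth is needed.

We start with some routine estimates, whose proofs are in the Appendix. Let $\kV_n$ be the increasing event that every ball of radius $\log n$ centered in $\B(2n^2)$ meets $\Xi$.

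\begin{lem}\label{lem-basic}
\begin{enumerate}
\item[(i)] For each $p\geq1$ we have $\|\sup_{x,y\in\B(1)}\tau(x,y)\|_p<\infty$ and $\|\tau(x,y)\|_p\leq C_p(1+|x-y|)$.
\item[(ii)] $\P(\sup_{x,y\in\B(r)}|\F(x,y)|>r^{3/5})$ decays faster than any power of $r$.
\item[(iii)] There is $\beta$ such that, for each $q_0\in\R^d$ and $t\geq0$, with probability at least $1-e^{-t}$ every finite sequence of distinct points $q_1,\dots,q_k\in\Xi$ satisfies
\[
\sum_{i=1}^k(1+|q_i-q_{i-1}|)\leq\beta\sum_{i=1}^k|q_i-q_{i-1}|^\alpha+t.
\]
\item[(iv)] $\P(\kV_n)\to1$. If $n$ is large, $\kV_n$ holds, $v\in\B(n^2)$ and $|q-v|\geq(\log n)^2$, then there is $x\in\Xi$ such that $|v-x'|^\alpha+|x'-q|^\alpha<|v-q|^\alpha$ for all $x'\in\B(x,1)$. In particular, no optimal path for $\T$ or $\tau$ jumps between $v$ and $q$.
\end{enumerate}
\end{lem}

The function $\sigma(r)=\E|\F(0,r\me)|$ is continuous. By Proposition~\ref{prop-power} and Lemma~\ref{lem-basic}, there is $\theta\in(0,1/4)$ such that
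\begin{equation}\label{sigma-bounds}
r^{2\theta}\leq\sigma(r)\leq2r^{3/5}\qquad\text{for large }r.
\end{equation}

\begin{Def}
A scale $R\geq1$ is \emph{regular} if, for all $r\geq1$,
\[
\sigma(r)\leq\bar\sigma(r):=\sigma(R)\max\{(r/R)^\theta,(r/R)^{3/4}\}.
\]
\end{Def}

There are arbitrarily large regular scales. Indeed, by \eqref{sigma-bounds} there are arbitrarily large $R_0$ such that the maximum of $\sigma(r)r^{-\theta}$ on $[1,R_0]$ is attained at $R_0$. The function $\sigma(r)r^{-3/4}$ has a maximizer on $[R_0,\infty)$, and any such maximizer is regular.

From now on $R$ is a regular scale and $s=\sigma(R)$. \emph{No constant depends on $R$, and $R$ is taken large after all other parameters have been fixed.} We have $s\geq R^{2\theta}$, $s/R\to0$, $\bar\sigma(1)\geq1$, and
\begin{equation}\label{sigma-growth}
\lambda^\theta\bar\sigma(r)\leq\bar\sigma(\lambda r)\leq\lambda\bar\sigma(r)\qquad\text{for }\lambda\geq1.
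\end{equation}

Fix a small $\e>0$, depending only on $\g$. Given $M\geq1$, put $\psi(r)=Ms(r/R)^{4/5}$. Let $\kR^\pm$ be the event that
\begin{equation}\label{def-R}
\pm\F(x,y)\leq\e\,\frac{|x_\perp|^2+|y_\perp|^2}{r}+\psi(r)
\quad\text{whenever } r\geq R,\ x,y\in\B(r),\ |x-y|\geq\frac r{10}.
\end{equation}
The event $\kR^+$ is increasing and $\kR^-$ is decreasing.

\begin{prop}\label{prop-regular}
There is $C$ such that, for every $M\geq1$ and all large regular $R$, $\P(\kR^+\cap\kR^-)\geq1-C/M$.
\end{prop}

\begin{prop}\label{prop-fast}
There are $c_*,C_*>0$ such that every large regular $R$ admits $r_*\in[R/2,2R]$ with the following property. With probability at least $c_*$, the value of $\tau(0,r_*\me)$ computed using only the points of $\Xi$ in $\{v\in\B(4R):|v_\perp|^2\leq C_*Rs\}$ is at most $\g r_*-c_*s$.
\end{prop}

We first deduce Theorem~\ref{thm-main} from these two propositions.

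\subsection{Proof of Theorem~\ref{thm-main} and Corollary~\ref{cor-main}}
Fix $M$ so that $\P(\kR^+\cap\kR^-\cap\kV_R)\geq0.99$ for large $R$. For a large integer $k$ to be chosen, put
\[
L=10kR,\qquad\Psi=\psi(L)=M(10k)^{4/5}s,\qquad\kT=\{v\in\B(L):|v_\perp|^2\leq L\Psi\}.
\]
Let $\kH_t$ be the event that there is a path $\gamma$ from some $q\in\Xi$ to some $y\in\Xi\cap\kT$ with
\[
2^{\alpha-1}|q|^\alpha+\T(\gamma)\leq\g y_\parallel-t.
\]
Let $\kR^-_{\rm out}$ be the event that the configuration $\Xi\setminus\kT$ belongs to $\kR^-$. It contains $\kR^-$.

\begin{lem}\label{lem-capture}
There is $C_1$ such that the following hold for all $k$ and $\rho$ and all large regular $R$.
\begin{enumerate}
\item[(i)] On $\kR^+\cap\kR^-$, the event $\kH_{C_1\Psi}$ does not occur.
\item[(ii)] Almost surely on $\kH_t\cap\kR^+\cap\kR^-_{\rm out}\cap\kV_R$, every $\me$-geodesic starting in $\B(\rho)$ has an initial segment which is a witness of $\kH_{t-C_1\Psi}$.
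\end{enumerate}
\end{lem}

\begin{proof}
On $\kH_t$, take $y\in\kT$ with $\ttau(0,y)\leq-t$. On $\kR^+\cap\kR^-$ we get
\[
-\psi(4L)\leq\ttau(0,4L\me)\leq\ttau(0,y)+\ttau(y,4L\me)\leq-t+C\Psi,
\]
which proves (i).

For (ii), consider an $\me$-geodesic from $q\in\B(\rho)\subset\kT$. Let $x$ be its last vertex in $\kT$, and $x'$ the next vertex. By $\kV_R$ we have $|x-x'|\leq(\log R)^2$, so $|x'|\leq2L$ and $|x'_\perp|^2\leq4L\Psi$. From $x'$ on, the geodesic uses only points outside $\kT$. Therefore both bounds in \eqref{def-R} apply to pairs of these vertices.

\step{1} We show that this part of the geodesic is straight. For $i\geq0$ put $r_i=2^{i+2}L$, and let $z_i$ be the first vertex after $x'$ outside $\B(r_i)$. Then $|z_i|\leq3r_i/2$. Otherwise the jump into $z_i$ would cost at least $(|z_i|/3)^\alpha$, whereas $\kR^+$ bounds its cost by $C|z_i|$. Put $u_i=(z_i-x')/|z_i-x'|$ and $\phi_i=|u_i-\me|$. Since $|z_{i+1}-z_i|\geq(z_{i+1}-z_i)\cdot u_{i+1}$,
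\[
|z_i-x'|+|z_{i+1}-z_i|-|z_{i+1}-x'|\geq\tfrac12|z_i-x'|\,|u_i-u_{i+1}|^2 .
\]
On the other hand, $\tau(x',z_i)+\tau(z_i,z_{i+1})=\tau(x',z_{i+1})$. Applying \eqref{def-R} with $r=3r_i$ to these three pairs gives
\[
|u_i-u_{i+1}|^2\leq C\e(\phi_i^2+\phi_{i+1}^2)+C\psi(r_i)/r_i,
\]
with $C$ depending only on $\g$. As $\e$ is small, it follows that
\[
\phi_i\leq2^{1/20}\phi_{i+1}+C2^{-i/10}\sqrt{\Psi/L}.
\]
The geodesic has direction $\me$, so (HN2) gives $\phi_i=O(2^{-i/5})$ as $i\to\infty$. Iterating the last display, we obtain $\phi_0\leq C\sqrt{\Psi/L}$. Thus $z=z_0$ satisfies $|z_\perp|^2\leq CL\Psi$ and $3L\leq z_\parallel\leq6L$.

\step{2} By Step 1 and \eqref{def-R}, $\ttau(y,z)\leq C\Psi$ and $\ttau(x',z)\geq-C\Psi$. For large $R$ we also have $\ttau(q,0)\leq\Psi$ and $\ttau(x,x')\geq-\Psi$. Since $q,x,x',z$ lie in this order on a geodesic,
\[
\ttau(q,x)=\ttau(q,z)-\ttau(x,x')-\ttau(x',z)\leq\ttau(q,0)+\ttau(0,y)+\ttau(y,z)+C\Psi\leq-t+C\Psi .
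\]
Finally $2^{\alpha-1}|q|^\alpha+\g|q|\leq\Psi$, so the segment from $q$ to $x$ is the required witness.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-main}]
Let $\kA_\rho$ be the event that any two $\me$-geodesics starting in $\B(\rho)$ share a vertex. We show that $\P(\kA_\rho)$ is bounded below uniformly in $\rho$.

Write $\P'$ for the conditional law given $\Xi\setminus\kT$. With probability at least $0.9$, the outside configuration satisfies $\P'(\kR^+\cap\kR^-\cap\kV_R)\geq0.9$. Fix such a configuration; it belongs to $\kR^-_{\rm out}$. Put $p_j=\P'(\kH_{jC_1\Psi})$. By Lemma~\ref{lem-capture}(i), $p_1\leq0.1$.

Consider the translates of the event in Proposition~\ref{prop-fast} by $ir_*\me$, $0\leq i<k$. They are increasing, and for large $k$ they depend only on $\Xi\cap\kT$. By the FKG inequality they all occur with probability at least $c_*^k$. In that case some path inside $\kT$ achieves $\ttau(0,kr_*\me)\leq-kc_*s$. Its last vertex $y$ satisfies
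\[
\ttau(0,y)\leq-kc_*s+\sup_{a\geq0}(\g a-a^\alpha)\leq-kc_*s/2 .
\]
Hence $p_j\geq c_*^k$ for all $j\leq j_*:=\lfloor kc_*s/(2C_1\Psi)\rfloor$. Note that $j_*\geq ck^{1/5}$ for large $k$.

If $p_{j+1}\leq2p_j^2$ held for all $1\leq j<j_*$, we would get $2p_{j_*}\leq5^{-2^{j_*-1}}$. We fix $k$, independently of $R$ and $\rho$, so large that this contradicts $p_{j_*}\geq c_*^k$. Then some $j<j_*$ satisfies $p_j^2<p_{j+1}/2$.

By Lemma~\ref{lem-capture}(ii), on $\kH_{(j+1)C_1\Psi}\cap\kR^+\cap\kV_R\cap\kA_\rho^c$ the event $\kH_{jC_1\Psi}$ has two disjoint witnesses. The FKG and BK inequalities for $\Xi\cap\kT$ give
\[
\P'(\kA_\rho)\geq0.9\,p_{j+1}-p_j^2\geq0.4\,c_*^k .
\]
Therefore $\P(\kA_\rho)\geq c_*^k/3$ for every $\rho$. Letting $\rho\to\infty$, with positive probability any two $\me$-geodesics share a vertex. This event is translation invariant, so it has probability one.

A tail of an $\me$-geodesic is an $\me$-geodesic. Hence any two $\me$-geodesics share infinitely many vertices. By uniqueness of finite geodesics they coalesce, and they coincide if they start at the same point. Existence is given by (HN3).
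\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor-main}]
By (HN2), every sequence $\Gamma(x,z_k)$ as in (i) has a subsequence converging to an $\hat x$-geodesic from $D(x)$. This geodesic is unique, so the whole sequence converges. If $q$ is a common vertex of the $\hat x$-geodesics from $D(x)$ and $D(y)$, then $\T(x,z_k)-\T(y,z_k)=\T(x,q)-\T(y,q)$ for large $k$. This proves (i).

By (HN3), a doubly infinite geodesic as in (ii) has directions $\hat x$ and $-\hat x$. Two of them coalesce at both ends, so there is at most one. It has zero density, because it eventually lies in arbitrarily narrow cones. By stationarity, the probability that it has a vertex in a given unit cube does not depend on the cube, and so is zero. This proves (ii).

The union in (iii) is a spanning tree by Theorem~\ref{thm-main}. A second end would produce a doubly infinite geodesic excluded by (ii).
\end{proof}

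\subsection{Proof of Proposition~\ref{prop-regular}}
Fix $p=2d/\theta$. We first improve the first-moment bound for the positive part $\F_+$ of $\F$.

\begin{lem}\label{lem-moment}
For $r\geq1$, $b(r):=\|\F_+(0,r\me)\|_p\leq C\bar\sigma(r)$.
\end{lem}

\begin{proof}
Put $A=\beta(\g+1)+1$. For $|x-y|=r$, let $\F^\circ(x,y)$ be the value of $\min\{\F_+(x,y),r\}$ computed from $\Xi\cap\B(x,Ar)$. By Lemma~\ref{lem-basic}(ii) and (iii), $\F^\circ=\F_+$ outside an event whose probability decays faster than any power of $r$. Together with Lemma~\ref{lem-basic}(i), this gives $\|\F^\circ-\F_+\|_p\leq C$.

Let $K\geq2$ be an integer and $r\geq K$. Cut $[0,r\me]$ into $K$ equal segments. Then $\F_+(0,r\me)$ is at most the sum of the values of $\F_+$ on the segments. The corresponding variables $\F^\circ$ split into at most $2A+2$ classes, each consisting of independent variables. Rosenthal's inequality \cite{Ros} states that $\E(\sum X_i)^p\leq C_p\{(\sum\E X_i)^p+\sum\E X_i^p\}$ for independent $X_i\geq0$. It yields
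\[
b(r)\leq C\big\{K\sigma(r/K)+K^{1/p}b(r/K)+K\big\},
\]
with $C$ independent of $K$. Choose $K$ with $CK^{1/p-\theta}\leq1/2$. By \eqref{sigma-growth},
\[
\frac{b(r)}{\bar\sigma(r)}\leq2CK+\frac12\,\frac{b(r/K)}{\bar\sigma(r/K)} .
\]
The ratio is bounded on $[1,K]$ by Lemma~\ref{lem-basic}(i), and the claim follows by induction.
\end{proof}

For $r\geq1$ and $0<\phi\leq2$, an \emph{$(r,\phi)$-brick} is a set $\br=x+[-r,r]\times[-\phi r,\phi r]^{d-1}$. Its \emph{poles} are the points $\br^\pm=x\pm4r\me$.

\begin{lem}\label{lem-brick}
For each $(r,\phi)$-brick $\br$ there is $Z_\br\geq0$ with $\|Z_\br\|_p\leq C\bar\sigma(r)$ such that
\[
\max\{\ttau(\br^-,x),\ttau(x,\br^+)\}\leq C\phi^2r+Z_\br\qquad\text{for all }x\in\br .
\]
\end{lem}

\begin{proof}
By symmetry we treat $\ttau(x,\br^+)$. Put $r_i=2^{-i}r$ and choose $m$ with $r_m\in[1,2)$. Subdivide $\br$ dyadically, and let $\br=\br_0\supset\dots\supset\br_m$ be $(r_i,\phi)$-bricks of the subdivision containing $x$. The vector $\br_i^+-\br_{i+1}^+$ has first coordinate in $[r_i,3r_i]$ and transversal part of length at most $C\phi r_i$. Hence
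\[
\ttau(x,\br^+)\leq\ttau(x,\br_m^+)+\sum_{i<m}\big\{\F_+(\br_{i+1}^+,\br_i^+)+C\phi^2r_i\big\}.
\]
There are $2^{(i+1)d}$ possible pairs at level $i$. By Lemma~\ref{lem-moment} and \eqref{sigma-growth}, the maximum of $\F_+$ over them has $L^p$ norm at most $C2^{id/p}\bar\sigma(r_i)\leq C2^{-i\theta/2}\bar\sigma(r)$. By Lemma~\ref{lem-basic}(i), the supremum of $|\ttau(x,\br_m^+)|$ over $x\in\br$ has norm at most $Cr^{d/p}\leq C\bar\sigma(r)$. Summing these bounds proves the lemma.
\end{proof}

This one-sided estimate is enough to compare $\F$, from both sides, with its values on a finite set of pairs.

\begin{lem}\label{lem-net}
Let $1/\delta$ be a sufficiently large integer, and consider an $(r,\phi)$-brick with $\delta r\geq1$. There are a deterministic set $\Pi$ of at most $2\delta^{-2d}$ pairs of points and a variable $Z\geq0$ with $\E Z\leq C\delta^{\theta/2}\bar\sigma(r)$ such that the following holds. For all $x,y$ in the brick with $|x-y|\geq r/20$, there are $\pi,\pi'\in\Pi$ within distance $C\delta r$ of $(x,y)$ with
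\[
\F(\pi)-C\delta\phi^2r-Z\leq\F(x,y)\leq\F(\pi')+C\delta\phi^2r+Z .
\]
Here $C$ does not depend on $\delta$.
\end{lem}

\begin{proof}
Cut the brick into $\delta^{-d}$ bricks of type $(\delta r,\phi)$, and let $Z=2\max Z_\br$ over these. Then $\|Z\|_p\leq C\delta^{-d/p}\bar\sigma(\delta r)\leq C\delta^{\theta/2}\bar\sigma(r)$. We may assume $x_\parallel\leq y_\parallel$. If $x\in\br_1$ and $y\in\br_2$, take $\pi=(\br_1^-,\br_2^+)$ and $\pi'=(\br_1^+,\br_2^-)$. The triangle inequality and Lemma~\ref{lem-brick} give the claim with $\ttau$ in place of $\F$.

Now $\F(x,y)=\ttau(x,y)-\g\Phi(y-x)$, where $\Phi(v)=|v|-v_\parallel$. Passing from $(x,y)$ to $\pi$ or $\pi'$ changes $v=y-x$ by at most $C\delta r$ in the first coordinate and $C\delta\phi r$ in the others. Along the way $|v|\geq r/40$, $v_\parallel\geq-|v|/2$ and $|v_\perp|\leq C\phi r$. There $|\partial_1\Phi|\leq2|v_\perp|^2/|v|^2\leq C\phi^2$ and $|\nabla_\perp\Phi|\leq C\phi$. So $\Phi$ changes by at most $C\delta\phi^2r$.
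\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop-regular}]
For integers $i,l\geq0$ put $r=2^iR$ and $h=4^l\psi(r)$. When $h\leq4r$, apply Lemma~\ref{lem-net} to the $(r,\sqrt{h/r})$-brick centered at $0$, with $\delta$ fixed so that $C\delta\leq\e/8$. Each pair $\pi$ that is used satisfies $\E|\F(\pi)|\leq C\bar\sigma(r)$. By Markov's inequality, the bound $|\F(x,y)|\leq\e h/4$ holds for all $x,y$ in the brick with $|x-y|\geq r/20$, except with probability $C\bar\sigma(r)/h=C4^{-l}2^{-i/20}/M$. The sum of these probabilities is at most $C/M$.

Suppose that all these bounds hold, and let $r',x,y$ be as in \eqref{def-R}. Choose $i$ with $r/2<r'\leq r$, and the least $l$ with $\max\{|x_\perp|^2,|y_\perp|^2\}\leq hr$. Then $h\leq4r$ for large $R$, and $h\leq\psi(r)+4(|x_\perp|^2+|y_\perp|^2)/r$. This gives \eqref{def-R}.
\end{proof}

\subsection{Proof of Proposition~\ref{prop-fast}}

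\begin{lem}\label{lem-tube}
Let $R$ be large and $r\geq R/2$. On $\kR^+\cap\kR^-$, every vertex $v$ of an optimal path for $\tau(0,r\me)$ satisfies $|v|\leq2r$ and $|v_\perp|^2\leq Cr\psi(r)$.
\end{lem}

\begin{proof}
We have $\tau(0,v)+\tau(v,r\me)=\tau(0,r\me)\leq1.1\g r$. If $|v|>2r$, then $\kR^-$ gives $\tau(0,v)\geq0.9\g|v|$, a contradiction. Now put $x^\pm=\pm3r\me$. By $\kR^+$,
\[
\tau(x^-,v)+\tau(v,x^+)\leq\tau(x^-,0)+\tau(0,r\me)+\tau(r\me,x^+)\leq6\g r+3\psi(3r).
\]
By $\kR^-$, the left side is at least $6\g r+(\g/5-\e)|v_\perp|^2/r-2\psi(3r)$.
\end{proof}

The idea for Proposition~\ref{prop-fast} is that a long geodesic has average speed almost exactly $1/\g$. If none of its pieces were faster than this, then many consecutive pieces would be straight and would have almost exactly this speed. This is exponentially unlikely. Put $W=\sqrt{Rs}$.

\step{1} We show that a straight piece is slow with positive probability. Since $\E\F\geq0$, we have $\E\F_+(0,R\me)\geq s/2$. By Lemma~\ref{lem-moment} and the Paley--Zygmund inequality, $\P(\F(0,R\me)\geq s/4)\geq2c_0$ for some $c_0>0$.

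For small $\eta>0$ put $R'=(1-8\eta)R$. For $i\in\Z$ and $y\in\eta W\Z^{d-1}$, let $\br_{i,y}$ be the $(\eta R,W/R)$-brick centered at $(iR',y)$. Let $\kE_{i,y}$ be the event that some $x\in\Xi\cap\br_{i,y}$ and $x'\in\Xi\cap\br_{i+1,y}$ satisfy $\ttau(x,x')\leq s/8$. The poles $\br_{i,y}^-$ and $\br_{i+1,y}^+$ differ by $R\me$. On $\kE_{i,y}$, Lemma~\ref{lem-brick} gives
\[
\F(\br_{i,y}^-,\br_{i+1,y}^+)\leq s/8+C\eta s+Z_{\br_{i,y}}+Z_{\br_{i+1,y}},
\]
and the last two terms have mean at most $C\eta^\theta s$. So we can fix $\eta$ such that $\P(\kE_{i,y})\leq1-c_0$.

\step{2} We find a fast piece on a long geodesic. Fix $M$ with $\P(\kR^+\cap\kR^-\cap\kV_R)\geq0.9$, and work on this event. Let $K$ be a large integer. For $1\leq i\leq K$, let $x^i$ be the first vertex with $x^i_\parallel\geq iR'$ on an optimal path for $\tau(0,KR\me)$. By Lemma~\ref{lem-tube} and $\kV_R$,
\begin{equation}\label{skeleton}
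|x^i_\parallel-iR'|\leq(\log R)^2,\qquad|x^i_\perp|\leq CK^{9/10}W .
\end{equation}
Put $t_i=\ttau(x^i,x^{i+1})+s/K$. By $\kR^+$ and \eqref{skeleton}, $\sum_{i<K}t_i\leq\ttau(x^1,x^K)+s\leq CK^{4/5}s$.

Suppose that $\F(x^i,x^{i+1})>-s/K$ for all $i<K$. Then $t_i\geq c|x^{i+1}_\perp-x^i_\perp|^2/R\geq0$. So there are $m=\lfloor K^{1/20}\rfloor$ consecutive indices over which the sum of the $t_i$ is at most $CmK^{-1/5}s$. For large $K$, each of these $t_i$ is at most $s/8$. By the Cauchy--Schwarz inequality, the total transversal displacement over these indices is at most $CmK^{-1/10}W\leq\eta W/2$. Hence the corresponding pieces of the path are witnesses of $\kE_{i,y}$ for one common $y$. Taking every second piece gives disjoint witnesses. By the BK inequality and a union bound over $y$ and the first index, this has probability at most $CK^d(1-c_0)^{\lfloor m/2\rfloor}$. We fix $K$ so that this is below $0.1$.

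\step{3} By Step 2 there is a deterministic $i$ such that, with probability at least $1/(2K)$, both \eqref{skeleton} and $\F(x^i,x^{i+1})\leq-s/K$ hold. Apply Lemma~\ref{lem-net} to the $(2R,CKW/R)$-brick centered at $iR'\me$. Choose $\delta$ so small that the total error in that lemma exceeds $s/(2K)$ with probability at most $1/(4K)$. Since $\Pi$ has bounded size, some pair $\pi\in\Pi$ at a distance $r_*\in[R/2,2R]$ satisfies $\P(\F(\pi)\leq-s/(2K))\geq c$. By invariance the same holds for the pair $(0,r_*\me)$.

Finally apply Lemma~\ref{lem-tube} with a larger $M$, for which $\P(\kR^+\cap\kR^-)\geq1-c/2$. With probability at least $c/2$, the optimal path is both fast and contained in the required region. This proves Proposition~\ref{prop-fast}. \qed

\section{Proof of Proposition~\ref{prop-power}}\label{sec-power}

Let $n$ be a large real number, $z=n\me$ and $\Lambda=(\log n)^2$. We first extract independent uniform edge weights from the Poisson process. The proof of the next proposition is in the Appendix.

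\begin{prop}\label{prop-weights}
On an enlarged probability space there are a $\sigma$-field $\kF$ and a number $\epsilon\in(0,1]$ with the following properties. The points $D(0),D(z)$, a set $\Xi_0\subset\Xi$ containing them, and a set $\kE$ of at most $n^{3d}$ edges of the complete graph on $\Xi_0$ are $\kF$-measurable. Moreover:
\begin{enumerate}
\item[(i)] On $\Xi_0$, $\T$ is the shortest-path metric of this graph for certain edge weights, and shortest paths are almost surely unique. The weights are nonnegative and $\kF$-measurable, except that each $e\in\kE$ carries an additional term $w_e$. Given $\kF$, the $w_e$ are independent and uniform on $[0,\epsilon]$.
\item[(ii)] The shortest path $\gamma$ from $D(0)$ to $D(z)$ satisfies $\E\sum_{e\in\kE\cap\gamma}w_e\geq n\Lambda^{-C_0}$, for a constant $C_0\geq1$.
\end{enumerate}
\end{prop}

Conditioning on $\gamma$ will reduce the problem to one dimension. An \emph{interval polytope} is a set
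\[
K=\{w\in[0,\infty)^N:\ w_i+\dots+w_j\leq c_{ij}\text{ for all }i\leq j\},\qquad0<c_{ij}<\infty .
\]
For $w\in K$ and $1\leq a\leq N$, the \emph{fiber} of $w$ at $a$ is $\{u\in\R^a:(u,w_{a+1},\dots,w_N)\in K\}$. We denote its volume by $V_a(w)$, so that $V_a(w)\leq V_a(0)$. Differential entropy is denoted by $h$.

\begin{prop}\label{prop-polytope}
For every $A\geq1$ there are $c>0$ and $k_0$ with the following property. Let $w$ be uniform on an interval polytope and $S=w_1+\dots+w_N$. Suppose that, for some integer $k\geq k_0$ and some $\rho>0$,
\begin{enumerate}
\item[(a)] at least $2^k$ indices $i$ satisfy $\E w_i\geq\rho$;
\item[(b)] $\E[V_a(0)/V_a(w)]\leq e^{Ak}$ for every $a$.
\end{enumerate}
Then $h(S)\geq\log\rho-1+ck$.
\end{prop}

\begin{proof}[Proof of Proposition~\ref{prop-power}]
Let $w=(w_1,\dots,w_N)$ list the variables $w_e$, $e\in\kE\cap\gamma$, in their order along $\gamma$. Let $\kK$ be generated by $\kF$, $\gamma$ and the remaining variables $w_e$. A path is shortest if and only if, between any two of its vertices, it costs no more than every path avoiding its edges. Hence, given $\kK$, the vector $w$ is uniform on an interval polytope $K$. Moreover $\T(0,z)-S$ is $\kK$-measurable.

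We check (b). Fix $\kF$, a candidate path $\gamma$, and the weights off $\gamma$. By Fubini's theorem,
\[
\int_K\frac{V_a(0)}{V_a(w)}\,dw\leq{\rm Vol}\{w:(w_1,\dots,w_a,0,\dots,0)\in K,\ (0,\dots,0,w_{a+1},\dots,w_N)\in K\}.
\]
Let $x$ be the terminal vertex of the $a$-th edge of $\kE\cap\gamma$. A shortest path remains shortest when weights off it are raised. So for $w$ in the set on the right, $\gamma$ is the concatenation of the shortest paths from $D(0)$ to $x$ and from $x$ to $D(z)$. In almost every configuration of weights, such a pair $(\gamma,a)$ is thus determined by $x$, for which there are at most $2|\kE|$ choices. Summing over $\gamma$ and $a$ and integrating over the other weights gives
\[
\E\sum_{a=1}^N\frac{V_a(0)}{V_a(w)}\leq2n^{3d}.
\]
Take $k=\lfloor\log_2\sqrt n\rfloor$ and $A=8d$, so that $e^{Ak}\geq n^{4d}$. By Markov's inequality, $K$ satisfies (b) with probability at least $1-1/n$.

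Next we check (a). By Lemma~\ref{lem-basic}(i) and (iii), $\E N^2\leq Cn^2$. We have $0\leq\E[S\mid\kK]\leq N$ and $\E S\geq n\Lambda^{-C_0}$. By the Paley--Zygmund and Chebyshev inequalities, with probability at least $c\Lambda^{-2C_0}$,
\[
\E[S\mid\kK]\geq n\Lambda^{-C_0}/2\qquad\text{and}\qquad N\leq n\Lambda^{2C_0}.
\]
Since $w_i\leq1$, condition (a) then holds with $\rho=\Lambda^{-4C_0}$.

Any random variable $S$ with a density satisfies $\E|S-b|\geq e^{h(S)-1}/2$ for all $b\in\R$. Applying this and Proposition~\ref{prop-polytope} conditionally on $\kK$, we get $\E|\T(0,z)-\g n|\geq\Lambda^{-C}e^{ck}$. This is at least a positive power of $n$.
\end{proof}

It remains to prove Proposition~\ref{prop-polytope}. We use Pr\'ekopa's theorem \cite{Pre} that marginals of log-concave functions are log-concave.

Split $\{1,\dots,N\}$ into $2^k$ consecutive intervals, each containing an index as in (a). These are the blocks of level $0$. Blocks of level $j+1$ are obtained by merging blocks of level $j$ in consecutive pairs. For a block $I$, write $w_{I^c}$ for the coordinates outside $I$, and put
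\[
Y(a)=\log\frac{V_a(0)}{V_a(w)}\geq0,\qquad m(I)=\min_{a\in I}Y(a).
\]
Let $\mu_j$ and $H_j$ be the averages of $\E m(I)$ and of $h(S\mid w_{I^c})$ over the blocks $I$ of level $j$. Then $\mu_j$ is nonincreasing and $H_j$ is nondecreasing.

\begin{lem}\label{lem-key}
There are an integer $J$ and $\eta>0$, depending only on $A$, such that $\mu_j-\mu_{j+J}\leq4AJ$ implies $H_{j+J}-H_j>\eta$.
\end{lem}

\begin{proof}[Proof of Proposition~\ref{prop-polytope}]
Let $\E w_i\geq\rho$. The density of $w_i$ is nonincreasing and log-concave on $[0,\infty)$. Its hazard rate is therefore nondecreasing, which bounds the density by $1/\E w_i$. Hence $\E\log w_i\geq\log\rho-1$. Given the other coordinates, $w_i$ is uniform on an interval of length at least $w_i$. It follows that $H_0\geq\log\rho-1$.

By (b) and Jensen's inequality, $\mu_0\leq Ak$, while $\mu_k\geq0$. If $k\geq4J$, then at least $k/(2J)$ of the ranges $[iJ,(i+1)J]\subset[0,k]$ satisfy the hypothesis of Lemma~\ref{lem-key}. Thus $h(S)=H_k\geq H_0+\eta k/(2J)$.
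\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem-key}]
The idea is the following. If the entropy does not grow, then the law of $S$ is pinned, and lowering the weights in one block must create room to its left. This makes $Y$ drop by a fixed amount on the left of the block and not on its right. Since the minima of $Y$ vary little from scale to scale, such a step can be detected by averaging over many scales. But the weights can be lowered while changing their law only by a bounded factor, so it cannot be detected.

Let $M=2^r$ be large, depending on $A$, and put $\ell=M^2$ and $J=r\ell$. Let $\eta$ be small, depending on $J$. Suppose that $\mu_j-\mu_{j+J}\leq4AJ$ and $H_{j+J}-H_j\leq\eta$. Let $B$ be a uniformly chosen block of level $j$, independent of $w$. Let $U\supset B$ be its ancestor of level $j+J$, and $B_0$ the leftmost block of level $j$ in $U$. All conditional laws below are taken with $B$ fixed.

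Put $X=w_{U^c}$. For $I\subset U$, let $\zeta_I$ be the total variation distance between the law of $S$ given $w_{I^c}$ and its law given $X$. Their mean relative entropy is $h(S\mid X)-h(S\mid w_{I^c})$. Pinsker's inequality therefore gives
\begin{equation}\label{pinsker}
\E\zeta_B\leq\sqrt\eta,\qquad\E\zeta_{B_0}\leq2^J\sqrt\eta .
\end{equation}

\step{1} We choose the amount by which $S$ will be lowered. Fix $U$ and put $Q(t)=\sup_y\P(y<S\leq y+t\mid X)$. The joint density $f$ of $(X,S)$ is log-concave. For a log-concave law, the total variation distance to its translate by $t$ is the largest mass of an interval of length $t$. Hence
\[
1-\E Q(t)=\iint\min\{f(x,y),f(x,y+t)\}\,dx\,dy .
\]
This is a continuous log-concave function of $t\geq0$, equal to $1$ at $0$. Choose $\Delta=\Delta(U)$ with $\E Q(4\Delta)=1/2$, and write $Q=Q(\Delta)$. Then $\E Q\leq1-2^{-1/4}<1/6$ and $Q\geq Q(4\Delta)/4$. So $\E[Q(1-Q)]\geq\frac14(\frac12-\frac16)=\frac1{12}$, and $\P(Q(1-Q)\geq1/24)\geq1/6$. By \eqref{pinsker}, for small $\eta$ the event
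\[
\kA=\{Q(1-Q)\geq1/24,\ \zeta_B\leq1/100\}
\]
has probability at least $1/7$. It is determined by $B$ and $w_{B^c}$.

\step{2} We construct two configurations $w^+$ and $w^-$, both equal to $w$ outside $B$. Off $\kA$ put $w^\pm=w$. On $\kA$, choose $y=y(X)$ such that $\{S\geq y+\Delta\}$ and $\{S\leq y\}$ have the same probability given $X$. This probability is at least $(1-Q)/2\geq1/48$, so both events have probability at least $1/100$ given $w_{B^c}$. Let $w^+$ and $w^-$ have the law of $w$ given $w_{B^c}$, conditioned on the first and on the second event respectively. Then
\begin{equation}\label{density}
\text{the laws of $(B,w^\pm)$ have density at most $100$ with respect to the law of $(B,w)$.}
\end{equation}

We couple $w^+$ and $w^-$ as follows. Use the partial sums within $B$ as coordinates. Each constraint then bounds one coordinate or the difference of two, so the admissible set is closed under the coordinatewise operations $\vee$ and $\wedge$. The two conditionings bound the last coordinate from below and from above. Hence the two uniform densities satisfy $f^+(x\vee x')f^-(x\wedge x')\geq f^+(x)f^-(x')$. By the Holley--Preston theorem \cite{Pres}, this implies stochastic domination. So we may assume that
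\begin{equation}\label{order}
w^-_1+\dots+w^-_i\leq w^+_1+\dots+w^+_i\qquad\text{for all }i .
\end{equation}
On $\kA$ we also have $S(w^-)\leq S(w^+)-\Delta$.

Let $Y^\pm$ be the function $Y$ for $w^\pm$. To the right of $B$ we have $Y^-=Y^+$. For $a$ to the left of $B$, \eqref{order} shows that the fiber of $w^+$ at $a$ is contained in that of $w^-$. So $Y^-(a)\leq Y^+(a)$ there.

\step{3} Put $\lambda=10^{-6}$. We show that, on an event $\kA'$ of probability at least $1/9$,
\begin{equation}\label{drop}
Y^-(a)\leq Y^+(a)-\lambda\qquad\text{whenever }\max B_0\leq a<\min B .
\end{equation}
Let $\kG_a=\sigma(w_i:i>a)$. This is a filtration as $a$ decreases, and $\E[\,\cdot\mid\kG_a]$ is the average over the fiber at $a$. Call $(B,w)$ \emph{bad} if
\[
\max_a\E[\zeta_{B_0}\mid\kG_a]>\lambda,\qquad\text{or if }\ Q\geq\tfrac1{24}\ \text{ and }\ \min_a\E[Q\mid\kG_a]<4\lambda .
\]
By Doob's inequality and \eqref{pinsker}, the first alternative has probability at most $2^J\sqrt\eta/\lambda$. By optional stopping, $\E[Q;\min_a\E[Q\mid\kG_a]<4\lambda]\leq4\lambda$, so the second has probability at most $96\lambda$. For small $\eta$ the total is at most $10^{-4}$. Let $\kA'$ be the part of $\kA$ on which neither $(B,w^+)$ nor $(B,w^-)$ is bad. By \eqref{density}, $\P(\kA')\geq1/7-1/50\geq1/9$.

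Work on $\kA'$ and fix $a$ as in \eqref{drop}. Let $\nu^\pm$ be the uniform law on the fiber of $w^\pm$ at $a$, and write $V_a(w^+)/V_a(w^-)=1-\vartheta$. The fibers are nested, so $\nu^+$ and $\nu^-$ are at total variation distance $\vartheta$. For $u\in\R^a$, let $S^\pm(u)$ be the sum of the coordinates of $(u,w^\pm_{a+1},\dots,w^\pm_N)$. Then $S^-\leq S^+-\Delta$, while $X$ is the same function of $u$ for both signs.

Let $y_*(X)$ attain the supremum defining $Q$, and put $G(X)=\P(S\leq y_*(X)\mid X)$. Since $\kG_a\subset\sigma(w_{B_0^c})$ and neither configuration is bad,
\[
\nu^-(S^-\leq y_*)\leq\nu^-(G)+\lambda,\qquad
\nu^+(S^+\leq y_*+\Delta)\geq\nu^+(G+Q)-\lambda\geq\nu^+(G)+3\lambda .
\]
On the other hand,
\[
\nu^-(S^-\leq y_*)\geq\nu^+(S^+\leq y_*+\Delta)-\vartheta,\qquad\nu^-(G)\leq\nu^+(G)+\vartheta .
\]
Together these give $\vartheta\geq\lambda$, which implies \eqref{drop}.

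\step{4} We detect the drop. For $1\leq i\leq\ell$, let $P_i\supset B$ be the block of level $j+ir$, and $P_i'$ its right half. Let $I_{i,1},\dots,I_{i,M}$ be the blocks of level $j+(i-1)r$ in $P_i$, from left to right, and define $t_i$ by $B\subset I_{i,t_i}$. The $t_i$ are independent, uniform on $\{1,\dots,M\}$, and independent of $(U,w)$. Put $u_{i,t}=m(I_{i,t})-m(P_i')$ and
\[
\xi_i=\mathbf 1_{\{3\leq t_i\leq M/2\}}\big(\arctan u_{i,t_i+1}-\arctan u_{i,t_i-1}\big),\qquad
\xi=\frac1\ell\sum_{i=1}^\ell\xi_i .
\]
The average over $t_i$ telescopes, so $|\E[\xi_i\mid w,P_i]|\leq2\pi/M$. The variables $\xi_i-\E[\xi_i\mid w,P_i]$, for $i=\ell,\dots,1$, are martingale differences of variance at most $\pi^2$. Hence $\E|\xi|\leq3\pi/M$. Using superscripts $\pm$ for the values at $w^\pm$, we get from \eqref{density} that
\begin{equation}\label{upper}
\E[\xi^--\xi^+]\leq2000/M .
\end{equation}

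Now suppose that $3\leq t_i\leq M/2$. Then $I_{i,t_i+1}$ and $P_i'$ lie to the right of $B$, while $I_{i,t_i-1}$ lies between $B_0$ and $B$. So
\[
\xi_i^--\xi_i^+=\arctan u^+_{i,t_i-1}-\arctan u^-_{i,t_i-1}\geq0,
\]
and on $\kA'$ we have $u^-_{i,t_i-1}\leq u^+_{i,t_i-1}-\lambda$ by \eqref{drop}.

It remains to bound the size of $u$. The quantity $m(P_i')-m(P_i)\geq0$ is at most the average of $m(I_{i,t})-m(P_i)$ over $t>M/2$. Therefore
\[
\frac1M\sum_{t=1}^M|u_{i,t}|\leq\frac3M\sum_{t=1}^M\big(m(I_{i,t})-m(P_i)\big).
\]
The right side has mean $3(\mu_{j+(i-1)r}-\mu_{j+ir})$, whose average over $i$ is at most $12Ar$. Put $b=10^5Ar$. By \eqref{density} and Markov's inequality, the average over $i$ of $\P(t_i\geq3,\ |u^+_{i,t_i-1}|>b)$ is at most $1/50$.

For large $M$, with probability at least $0.99$, at least $2\ell/5$ of the indices satisfy $3\leq t_i\leq M/2$. So the average over $i$ of $\P(\kA',\ 3\leq t_i\leq M/2)$ is at least $1/25$. We conclude that
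\[
\E[\xi^--\xi^+]\geq\frac1{50}\cdot\frac{\lambda}{1+(b+1)^2}.
\]
Since $b=10^5A\log_2M$, this contradicts \eqref{upper} when $M$ is large.
\end{proof}

\section{Appendix}

\subsection{Proof of Lemma~\ref{lem-basic}}
(i) For $x,y\in\B(1)$ we have $\tau(x,y)\leq2^\alpha(1+|D(0)|)^\alpha$, which has all moments. The second bound follows from the triangle inequality.

(ii) By (i) and the triangle inequality, it is enough to treat $x,y\in\Z^d$, with threshold $r^{3/5}/2$. We use a union bound, applying (HN1) when $|x-y|\geq\sqrt r$, and (i) with large $p$ otherwise.

(iii) Choose $\beta$ with $\int_{\R^d}e^{1+|y|-\beta|y|^\alpha}dy\leq1/2$. By the Mecke formula, the sum over all the sequences in question of $\prod_i\exp(1+|q_i-q_{i-1}|-\beta|q_i-q_{i-1}|^\alpha)$ has mean at most $1$. Markov's inequality gives the claim.

(iv) We have $\P(\kV_n)\to1$ by a union bound, since $d\geq2$. Put $\Lambda=(\log n)^2$ and $\ell=|q-v|$. Take $x\in\Xi$ within $\log n$ of the point of $[v,q]$ at distance $\Lambda/2$ from $v$. For $x'\in\B(x,1)$,
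\[
|v-x'|^\alpha+|x'-q|^\alpha\leq(\Lambda/2+2\log n)^\alpha+(\ell-\Lambda/2+2\log n)^\alpha .
\]
For large $n$ this is less than $\ell^\alpha$ when $\ell=\Lambda$, and then for all $\ell\geq\Lambda$ by convexity. \qed

\subsection{Proof of Proposition~\ref{prop-weights}}
Put $\eta=\Lambda^{-2\alpha d-2d-1}$. Let $\delta$ be a negative power of $\Lambda$ with $\delta^{\alpha-1}+\Lambda^\alpha\delta\leq\eta^2$. A \emph{cell} is a cube of the grid $\delta\Z^d$ contained in $\B(n^2)$. Its \emph{core} is the concentric ball of radius $\delta/4$. There are at most $n^{3d}$ cells.

\step{1} We construct the weights. A cell is a \emph{triple} if it contains exactly three points $a,v,b$ of $\Xi$, where $a,b$ lie in the core, $|a-b|\geq\eta\delta$, and $v\in\B(\frac{a+b}2,\eta^2\delta)$. We call $v$ the \emph{middle point}. Reveal which cells are triples, and all points other than the middle points. Given this information, the middle points are independent and uniform in their balls.

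A triple is \emph{clean} if, with conditional probability one, $v\notin\{D(0),D(z)\}$ and $\T(v,q)<|v-q|^\alpha$ for all $q\in\Xi\setminus\{a,v,b\}$. A geodesic can pass through the middle point of a clean triple only between $a$ and $b$. The cost of doing so is $\omega(v)=|a-v|^\alpha+|v-b|^\alpha<|a-b|^\alpha$.

On the ball of $v$, the function $\omega$ has its minimum $\omega_0$ at the center, its Hessian has eigenvalues in $[\Lambda^{-C},\Lambda^C]$, and $|\nabla\omega|\leq1$. Let $\epsilon$ be a sufficiently small power of $1/\Lambda$, in the sense that $\epsilon=\Lambda^{-C'}$ with $C'$ large. Then each value in $[\omega_0+\epsilon,\omega_0+2\epsilon]$ is taken on every radius of the ball, at distance at least $\Lambda^{-C}$ from the center. In polar coordinates we see that the law of $\omega(v)$ dominates $\varkappa$ times the uniform law on this interval, where $\varkappa=\Lambda^{-C}$.

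Using extra randomness, we can therefore declare the clean triples \emph{active} independently with probability $\varkappa$, in such a way that $w=\omega(v)-\omega_0-\epsilon$ is uniform on $[0,\epsilon]$ given activity. Let $\kF$ record the information revealed above, which triples are active, and the middle points of the other triples. Let $\Xi_0$ be $\Xi$ without the active middle points. Let $\kE$ consist of the edges $\{a,b\}$ of the active triples, with weights $\omega(v)$. Every other edge $\{x,y\}$ has weight $|x-y|^\alpha$. This proves (i).

\step{2} We find many cells in which a triple can be inserted. By Lemma~\ref{lem-basic} and Poisson tail bounds, the following hold with probability tending to one:
\begin{itemize}
\item the event $\kV_n$ occurs;
\item every ball of radius $2\Lambda$ centered in $\B(n^2)$ contains at most $\Lambda^{2d}$ points;
\item the number of jumps and the Euclidean length of $\Gamma(0,z)$ are at most $Cn$.
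\end{itemize}
Fix such a configuration. All jumps of $\Gamma(0,z)$ are shorter than $\Lambda$, and their total length is at least $n-2\log n$. So for some $c>0$, at least $n/(3\Lambda)$ of them are longer than $c$. Put
\[
f(x)=\min_{q\in\Xi}\{\T(0,q)+|q-x|^\alpha\},\qquad f'(x)=\min_{q\in\Xi}\{|x-q|^\alpha+\T(q,z)\}.
\]
There is $c_1>0$ such that passing through any point within $2c_1$ of the midpoint of such a jump makes the jump cheaper. Thus the cell containing the midpoint is at distance at least $c_1$ from $\Xi$, and $f+f'<\T(0,z)$ on it. Each cell arises from at most $\Lambda^{2d}$ jumps. After discarding the cells within distance $\Lambda$ of $0$ or $z$, at least $n\Lambda^{-C}$ cells remain.

Fix one of them, with center $x_0$. For $x,x'$ in this cell and $c_1/2\leq|q-x|\leq2\Lambda$, Taylor's formula gives
\begin{equation}\label{taylor}
|q-x'|^\alpha=|q-x|^\alpha-\alpha|q-x|^{\alpha-1}\,\frac{q-x}{|q-x|}\cdot(x'-x)+O(\Lambda^\alpha\delta^2).
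\end{equation}
By Lemma~\ref{lem-basic}(iv), the minimizers $q,q'$ for $f(x),f'(x)$ are within $\Lambda$ of $x$. In particular $f$ and $f'$ are $\Lambda^\alpha$-Lipschitz on the cell.

\step{3} We choose $a$ and $b$. Let $x$ minimize $f+f'$ on the core, with minimizers $q,q'$ as above. Since $f(x)+f'(x)<\T(0,z)$, we have $|q-q'|^\alpha>|q-x|^\alpha+|x-q'|^\alpha$. So the unit vectors $u,u'$ from $x$ towards $q,q'$ make an angle of at least $\pi/3$, and $|u+u'|\leq\sqrt3$. The numbers
\[
u\cdot(x_0+\tfrac\delta4u-x)\qquad\text{and}\qquad u'\cdot(x_0+\tfrac\delta4u'-x)
\]
are therefore nonnegative, with sum at least $(2-\sqrt3)\delta/4$. By \eqref{taylor}, $\min f+\min f'\leq\min(f+f')-2c_2\delta$ for some $c_2>0$, all minima being over the core. By the Lipschitz bound, the pairs $(a,b)$ in the core with
\begin{equation}\label{pair}
f(a)+f'(b)\leq\min(f+f')-c_2\delta
\end{equation}
have volume at least $c\delta^{2d}\Lambda^{-2\alpha d}$. We keep only those which also satisfy
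\begin{equation}\label{oblique}
\Big|(b-a)\cdot\frac{q-x_0}{|q-x_0|}\Big|\geq\eta\delta\qquad\text{for all }q\in\Xi\cap\B(x_0,2\Lambda).
\end{equation}
This removes a volume of at most $C\Lambda^{2d}\eta\delta^{2d}$, so a volume of at least $\Lambda^{-C}$ remains. There is at least one such $q$, so $|a-b|\geq\eta\delta$.

\step{4} Add to $\Xi$ such a pair $a,b$ and any $v\in\B(\frac{a+b}2,\eta^2\delta)$. The cell becomes a triple, and we claim that it is clean. Resampling the middle points moves each of them by less than $\delta$. After any such move, $v\notin\{D(0),D(z)\}$ by $\kV_n$. Let $q$ be a point outside the triple. If $|q-v|\geq\Lambda$, then $\T(v,q)<|v-q|^\alpha$ by Lemma~\ref{lem-basic}(iv). Otherwise, by \eqref{oblique}, one of $a,b$, say $a$, satisfies $(a-v)\cdot(q-v)/|q-v|\geq\eta\delta/3$. Then \eqref{taylor} gives
\[
|q-a|^\alpha+|a-v|^\alpha\leq|q-v|^\alpha-c\eta\delta+C\eta^2\delta<|q-v|^\alpha .
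\]
This proves the claim.

By \eqref{pair}, the new passage time from $0$ to $z$ is at most
\[
f(a)+\delta^\alpha+f'(b)<\min(f+f')<\T(0,z).
\]
So the new geodesic visits the triple, and its first and last points there are different. By cleanness they are $a$ and $b$. All old points are at distance at least $c_1$, so between $a$ and $b$ the geodesic passes through $v$ alone.

Finally apply the Mecke formula to the three points $a,v,b$. There are at least $n\Lambda^{-C}$ cells, each with a volume at least $\Lambda^{-C}$ of admissible pairs. Integrating over $v$ and the extra randomness contributes the factor ${\rm Vol}(\B(\eta^2\delta))\,\varkappa\,\epsilon/2\geq\Lambda^{-C}$. Hence $\E\sum_{e\in\kE\cap\gamma}w_e\geq n\Lambda^{-C_0}$, which is (ii). \qed

\end{document}
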